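\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\ep}{\varepsilon}
\newcommand{\fin}{\hfill$\blacksquare$}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rad}{rad}
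\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Uniform Stability of Lie Algebra Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that unitary representations of a compact semisimple Lie algebra are uniformly stable: skew-adjoint operators that obey its commutation relations up to a small error $\ep$ in operator norm lie within $C\ep$ of operators that obey them exactly. The constant depends neither on the dimension of the Hilbert space nor on the size of the operators. This establishes the stability conjectured by Ioos, Kazhdan and Polterovich, under weaker hypotheses and with an optimal bound that is new even for $\su(2)$. The proof treats the error as the curvature of a connection on a Hilbert bundle over the group, and embeds this bundle in a flat one. We then determine which finite-dimensional real Lie algebras are stable, and with which exponent. Finally, we work out an example for $\su(3)$ which shows that the error must be assumed small.
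\end{abstract}

\maketitle

\section{Introduction}

This article is about correcting approximate commutation relations to exact ones, with estimates that survive the semiclassical limit. We do so by studying the parallel transport that the approximate relations define on a Lie group.

\subsection{Almost Representations in Quantum Mechanics}
Suppose that a Lie algebra $\g$ acts on a closed symplectic manifold with comoment map $\mu$, and let $T_k$ be a quantization at $\hbar=1/k$. The operators $-ikT_k(\mu_a)$, for $a\in\g$, obey the relations of $\g$ only approximately. If Dirac's commutator rule holds for these functions with remainder $O(k^{-3})$, then the error in the relations is $O(1/k)$. Meanwhile the operators typically have norm of order $k$, and the dimension of the Hilbert space grows with $k$. Recovering an exact symmetry therefore calls for estimates in which neither of these two quantities appears.

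Throughout, $\g$ is a finite-dimensional real Lie algebra with a Euclidean norm, and $\fu(\cH)$ is the space of bounded skew-adjoint operators on a complex Hilbert space $\cH$. We write $\|\cdot\|_p$ for the Schatten norms, with $2\le p\le\infty$, and $\|\cdot\|=\|\cdot\|_\infty$ for the operator norm. The norm of a linear or bilinear map on $\g$ is the supremum over unit vectors.

\begin{definition}
An {\it almost representation} of $\g$ is any linear map $x:\g\to\fu(\cH)$. Its {\it curvature} is
$$F_x(a,b):=[x(a),x(b)]-x([a,b])\,,\qquad a,b\in\g\,.$$
We call $x$ a {\it representation} when $F_x=0$.\fin
\end{definition}

Ioos, Kazhdan and Polterovich proved the following for $\su(2)$ \cite[Theorem 1.2]{IKP}. Fix $r>0$ and $c\in\R$, and let $x_1,x_2,x_3$ be skew-Hermitian matrices, indexed modulo $3$, such that
\begin{equation}\label{R}
\Big\|\sum_j x_j^2+\frac{k^2}4+\frac{kc}2\Big\|\le r\,,\qquad
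\big\|[x_j,x_{j+1}]-x_{j+2}\big\|\le \frac rk\,,\qquad \dim\cH<2(k+c)\,.
\end{equation}
If the integer $k$ is large, then $c$ is an integer, $\dim\cH=k+c$, and the $x_j$ lie within a bounded distance of an irreducible representation. Their proof uses the ladder operators of $\su(2)$. They conjectured that the analogous result holds for all compact Lie algebras, with the first condition expressed through the Casimir element \cite[Conjecture 1.4]{IKP}.

\subsubsection*{The Connection of an Almost Representation}
Our approach comes from the dynamical quantization of Casals, Herczeg and Waldron \cite{CHW}, in which a quantum system is a flat connection on a Hilbert bundle and its states are the parallel sections. We borrow two ideas from that work. First, on $S^3=SU(2)$, flatness of a connection with constant coefficients in an invariant coframe is equivalent to the $\su(2)$ relations \cite[Section 5]{CHW}. Second, relations that fail to close can be made to close by adding auxiliary variables to the fibers. This is the conversion of constraints of \cite{BF}, as used in \cite[Section 2]{CHW}.

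Accordingly, let $G$ be the simply connected group of $\g$ and $\theta$ its left Maurer--Cartan form. On the Hilbert bundle $G\times\cH$ we have the connection
\begin{equation}\label{nabla}
\nabla=d+x(\theta)\,,\qquad \nabla^2(a,b)=F_x(a,b)\,,
\end{equation}
where $a$ and $b$ are viewed as left-invariant vector fields. Its parallel transport is unitary, however large $x$ may be, and this is why our estimates involve only $F_x$.

\subsection{Summary of Contributions}
The main result needs no Casimir condition and no bound on the dimension.

\begin{theorem}\label{main}
Let $\g$ be compact semisimple. There exist $\ep_0,C>0$, depending only on $\g$ and its norm, with the following property. For every Hilbert space $\cH$ and every almost representation $x:\g\to\fu(\cH)$ with $\|F_x\|\le\ep_0$, there is a representation $\rho:\g\to\fu(\cH)$ such that
$$\|x-\rho\|_p\le C\,\|F_x\|_p\qquad\mbox{for all } 2\le p\le\infty\,.$$
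\end{theorem}

The linear bound is optimal. Indeed, when $\dim\cH=1$ the only representation is zero, and $\|F_x\|$ is comparable to $\|x\|$.

To state the analog of \eqref{R}, give $\g$ an invariant inner product with orthonormal basis $\{e_j\}$. Let $\delta$ be the half-sum of the positive roots and $V_\mu$ the irreducible representation of highest weight $\mu$. Choose basic homogeneous Weyl invariants $p_1,\ldots,p_l$, of degrees $d_i$, with $p_1=|\cdot|^2$. By the Harish-Chandra isomorphism there are central elements $z_i$ of the complexified enveloping algebra that act on $V_\mu$ by $p_i(\mu+\delta)$. In particular, $z_1=|\delta|^2-\sum_je_j^2$. Fix an expression for each $z_i$ as a noncommutative polynomial of degree $d_i$ in the $e_j$, and use it to define $x(z_i)$.

\begin{corollary}\label{conj}
Let $\g$ be compact semisimple and $r>0$. There are $k_0,C$ such that the following hold for all integers $k\ge k_0$ and all almost representations with $0<\dim\cH<\infty$ and $\|F_x\|\le r/k$.
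\begin{enumerate}[(a)]
\item Suppose that $\|x(z_1)-\kappa\|\le r$, where $0\le\kappa\le rk^2$. Then $x$ is within $C/k$ of a representation all of whose highest weights lie in
$$\Lambda:=\big\{\mu\mbox{ dominant integral}:\ \big|\,|\mu+\delta|^2-\kappa\,\big|\le C\big\}\,.$$
In particular $\Lambda\neq\emptyset$, and the representation is irreducible if $\dim\cH<2\min_{\mu\in\Lambda}\dim V_\mu$.
\item Fix a regular dominant integral weight $\lambda$ and a real linear combination $\nu$ of weights, on which $k_0$ and $C$ may also depend. Suppose that $\|x(z_i)-p_i(k\lambda+\nu)\|\le rk^{d_i-2}$ for all $i$. Then $\nu$ is integral, and $x$ is within $C/k$ of a multiple of $V_{k\lambda+\nu-\delta}$. The multiplicity is one if $\dim\cH<2\dim V_{k\lambda+\nu-\delta}$.
\end{enumerate}
\end{corollary}

For $\su(2)$, with $\lambda$ the fundamental weight and $\nu=c\lambda$, part (b) is the theorem of \cite{IKP} with the distance improved from $O(1)$ to $O(1/k)$. The conjecture does not spell out its hypotheses in higher rank. Part (a) is the version with the quadratic Casimir alone, and part (b) supplies the exact integrality and dimension statements. Remark~\ref{four} explains why the latter require the other Casimirs.

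Theorem~\ref{main} is deduced from the following conversion result, which has no smallness hypothesis.

\begin{theorem}\label{dilate}
Let $\g$ be compact semisimple. For every almost representation $x:\g\to\fu(\cH)$ there are a unitary representation $R$ of $G$ on a Hilbert space $\cK$, and an isometry $V:\cH\to\cK$ with range in the smooth vectors, such that
$$\|dR(a)V-Vx(a)\|_p\le C\,|a|\,\|F_x\|_p\qquad\mbox{for all } a\in\g,\ 2\le p\le\infty\,.$$
The constant $C$ depends only on $\g$ and its norm.
\end{theorem}

Next we drop all assumptions on $\g$. Its {\it modulus of stability} is
$$\omega_\g(\ep):=\sup\Big\{\inf_\rho\|x-\rho\|\ :\ \dim\cH<\infty,\ \|F_x\|\le\ep\Big\}\,,$$
where $\rho$ runs over the representations on $\cH$. Let $\fn$ be the span of those $b\in\g$ for which there is some $a\in\g$ with $e^{t\ad a}b\to0$ as $t\to+\infty$. This is an ideal by Lemma~\ref{contract}.

\begin{theorem}\label{classify}
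Let $\g$ be a finite-dimensional real Lie algebra, and let $\fk$ stand for a compact semisimple Lie algebra or zero.
\begin{enumerate}[(i)]
\item If $\g/\fn\cong\fk\oplus\R^m$ with $m\le1$, then $\omega_\g(\ep)=O(\ep)$ as $\ep\to0$.
\item If $\g/\fn\cong\fk\oplus\R^2$, then $\omega_\g(\ep)$ has exact order $\ep^{1/2}$ as $\ep\to0$.
\item In every other case, $\omega_\g(\ep)=\infty$ for all $\ep>0$.
\end{enumerate}
\end{theorem}

Thus $\fu(n)$ falls under (i), and $\fu(n)\oplus\fu(m)$ under (ii). Compact Lie algebras with center of dimension at least three fall under (iii), as do the Heisenberg and Euclidean algebras. Finally, Proposition~\ref{su3} exhibits almost representations of $\su(3)$ with bounded curvature and unbounded distance from all representations. Hence Theorem~\ref{main} is false without the threshold $\ep_0$, and Theorem~\ref{dilate} is false without the auxiliary states.

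\subsection{Related Results and Works}
The closest earlier work is \cite{IKP}. Besides the theorem recalled above, it treats general compact $\g$ by a Newton iteration. That result assumes the invertibility of an ``almost-Casimir'' operator built from $x$, and its bounds involve the norm of the inverse. We know of no earlier estimate in terms of the curvature alone.

For groups, stability of almost representations goes back to Grove--Karcher--Ruh \cite{GKR} and Kazhdan \cite{Kaz}; see \cite{BMS} for a recent extension to quantum groups. Dilating into a regular representation and then averaging is the method of Gowers--Hatami \cite{GH} and De Chiffre--Ozawa--Thom \cite{DOT}, and Theorem~\ref{dilate} is an infinitesimal counterpart of their results. Those theorems compare unitaries, whereas here we must compare generators of arbitrarily large norm. The local frames of Lemma~\ref{frames} are standard in the theory of almost flat bundles \cite{Gro}.

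The abelian cases of Theorem~\ref{classify} are known, and we use them as inputs. The stability of $\R^2$ is Lin's theorem \cite{Lin}, with the sharp exponent due to Kachkovskiy and Safarov \cite{KS}. The instability of $\R^3$ is shown by Davidson \cite{Dav}. The ideal $\fn$ is modeled on the exponential radical of a solvable group \cite{Osin}.

\medskip
{\bf Structure}: Section~\ref{sec:flat} studies the connection \eqref{nabla} and proves Theorem~\ref{dilate}. Section~\ref{sec:compact} removes the auxiliary states and obtains Theorem~\ref{main} and Corollary~\ref{conj}. Section~\ref{sec:general} proves Theorem~\ref{classify}, and Section~\ref{sec:su3} is devoted to the example for $\su(3)$. The letter $C$ denotes constants that are independent of $\cH$, $x$ and $p$.

\section{Almost Flat Hilbert Bundles}\label{sec:flat}

In this section and the next, $\g$ is compact semisimple with an invariant inner product. The simply connected group $G$ is then compact. We give it the corresponding bi-invariant metric and the Haar probability measure, and abbreviate $F=F_x$. For a smooth operator-valued function $u$ on an open subset of $G$, set
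$$D_au:=a\cdot u-u\,x(a)\,,$$
where $a\cdot u$ is the derivative along the left-invariant field $a$. Since $(D_au)^*=\nabla_a(u^*)$, the function $Du$ measures how far the frame $u^*$ is from being parallel.

\subsection{Parallel Transport}
Let $\sigma(t,s)$, with $0\le t\le 1$, be a smooth family of paths in $G$ starting at the identity. Put $A_t=x(\theta(\partial_t\sigma))$ and $A_s=x(\theta(\partial_s\sigma))$. The equation
$$\partial_tU=UA_t\,,\qquad U(0,s)=1\,,$$
defines unitaries $U(t,s)$ that depend smoothly, in norm, on $t$ and on any parameters.

\begin{lemma}\label{variation}
At $t=1$ we have
$$\|\partial_sU-UA_s\|_p\le\|F\|_p\int_0^1|\partial_s\sigma|\,|\partial_t\sigma|\,dt\,.$$
\end{lemma}

\begin{proof}
Let $Z=\partial_sU-UA_s$, which vanishes at $t=0$. Then
$$\partial_tZ=ZA_t+U\big(\partial_sA_t-\partial_tA_s+[A_s,A_t]\big)\,.$$
By the Maurer--Cartan equation, the bracketed expression equals $F(\theta(\partial_s\sigma),\theta(\partial_t\sigma))$. Hence
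$$\partial_t(ZU^{-1})=U\,F\big(\theta(\partial_s\sigma),\theta(\partial_t\sigma)\big)\,U^{-1}\,.$$
Now integrate, using that $U$ is unitary.
\end{proof}

\subsection{Local Frames}
Fix an open ball $\mathbb B\subset\g$ about the origin, of radius smaller than the injectivity radius of $G$. Cover $G$ by finitely many sets $O_i=\exp(a_i)\exp(\mathbb B)$, $1\le i\le m$. Choose real smooth functions $\chi_i$, compactly supported in $O_i$, with $\sum_i\chi_i^2=1$. For a bounded operator $B$, write
$$\beta(B):=\sup_{|a|\le1}\|[B,x(a)]\|\,.$$

\begin{lemma}\label{frames}
There are smooth unitary-valued functions $u_i$ on $O_i$ such that
\begin{enumerate}[(i)]
\item $\|D_au_i\|_p\le C|a|\,\|F\|_p$ on $O_i$,
\item $\|u_i-u_j\|_p\le C\|F\|_p$ on $\supp\chi_i\cap\supp\chi_j$,
\item $\|[B,u_i]\|\le C\beta(B)$ on $O_i$, for every bounded operator $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g=\exp(a_i)\exp(b)$ with $b\in\mathbb B$, let $u_i(g)$ be the value at $t=1$ of the transport $U$ along $t\mapsto\exp(ta_i)\exp(tb)$. These paths have bounded derivatives in $t$ and in $g$, so Lemma~\ref{variation} gives (i). Integrating $\partial_t([B,U]U^{-1})=U[B,A_t]U^{-1}$ gives (iii).

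For (ii), take $g_0\in\supp\chi_i\cap\supp\chi_j$. Because $G$ is simply connected, the two paths that define $u_i(g_0)$ and $u_j(g_0)$ are smoothly homotopic with fixed endpoints. For such a homotopy $A_s$ vanishes at $t=1$. Lemma~\ref{variation} thus gives
$$\|u_i(g_0)u_j(g_0)^*-1\|_p\le C_{g_0}\|F\|_p\,,$$
where $C_{g_0}$ depends only on the homotopy. Since $x(a)$ is skew-adjoint,
$$a\cdot(u_iu_j^*)=(D_au_i)u_j^*+u_i(D_au_j)^*\,.$$
By (i), the bound therefore extends, with a larger constant, to a small ball about $g_0$ in $O_i\cap O_j$. Finitely many such balls, chosen independently of $x$, cover $\supp\chi_i\cap\supp\chi_j$.
\end{proof}

\subsection{Proof of Theorem \ref{dilate}}\label{ssec:dilate}
Gluing the frames $u_i$ by a partition of unity destroys their unitarity. We restore it by placing the discrepancies in $m$ auxiliary copies of the fiber. Define smooth functions on $G$ by
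$$v_0:=\sum_{i=1}^m\chi_i^2u_i\,,\qquad v_i:=\chi_i\,(u_i-v_0)\,,\quad 1\le i\le m\,.$$
Expanding gives $\sum_{i\ge1}v_i^*v_i=1-v_0^*v_0$, that is,
\begin{equation}\label{unit}
\sum_{i=0}^mv_i^*v_i=1\,.
\end{equation}

We claim that each $v_i$ is almost parallel. At a given point, pick $j$ with $\chi_j\ne0$. Since $\sum_ia\cdot\chi_i^2=0$, we have
$$D_av_0=\sum_i\chi_i^2\,D_au_i+\sum_i(a\cdot\chi_i^2)(u_i-u_j)\,.$$
Moreover, for $i\ge1$,
$$D_av_i=(a\cdot\chi_i)\sum_{h=1}^m\chi_h^2\,(u_i-u_h)+\chi_i\,(D_au_i-D_av_0)\,.$$
Lemma~\ref{frames} bounds every term, so that
\begin{equation}\label{Dv}
\|D_av_i\|_p\le C|a|\,\|F\|_p\,,\qquad 0\le i\le m\,.
\end{equation}

Let $\cK=L^2(G,\cH^{\oplus(m+1)})$ be the section space of the enlarged bundle. The generators of the right regular representation $(R(h)f)(g)=f(gh)$ are the covariant derivatives $dR(a)f=a\cdot f$ of the trivial flat connection. Define
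$$(V\psi)(g):=\big(v_0(g)\psi,\ldots,v_m(g)\psi\big)\,.$$
By \eqref{unit}, $V$ is an isometry, and its range consists of smooth sections. The operator $E=dR(a)V-Vx(a)$ has components $D_av_i$. Hence, using $p\ge2$,
$$\|E\|_p^2=\|E^*E\|_{p/2}\le\sum_i\int_G\|D_av_i(g)\|_p^2\,dg\le C|a|^2\|F\|_p^2\,.$$
This proves Theorem~\ref{dilate}.\hfill$\Box$

\section{Stability of Compact Semisimple Lie Algebras}\label{sec:compact}

We keep the data $(\cK,R,V)$ of Subsection~\ref{ssec:dilate}. When the curvature is small, the range of $V$ is close to an $R$-invariant subspace. The task is to identify this subspace with $\cH$ while keeping control of the generators.

\subsection{Removing the Auxiliary States}\label{ssec:remove}
Suppose that one-parameter unitary groups, both denoted $\cU_t$, are given on $\cH$ and on $\cK$. For a bounded operator $T$ from either space to either space, put
$$\Lip(T):=\sup_{t\ne0}|t|^{-1}\,\|\cU_tT\,\cU_t^{-1}-T\|_p\,.$$
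This seminorm vanishes on the identity, is invariant under adjoints, and is lower semicontinuous for norm limits. It also satisfies
\begin{equation}\label{rules}
\begin{aligned}
\Lip(ST)&\le\Lip(S)\|T\|+\|S\|\Lip(T)\,,\\
\Lip\big((1-T)^{-1/2}\big)&\le4\Lip(T)\qquad\mbox{if } T=T^*,\ \|T\|\le\tfrac12\,.
\end{aligned}
\end{equation}
The second rule follows from the first, because the Taylor coefficients of $(1-t)^{-1/2}$ lie in $(0,1]$ and $\sum_{n\ge1}n2^{1-n}=4$.

For the proof of Theorem~\ref{main}, fix a unit vector $a\in\g$, and take $\cU_t=e^{tx(a)}$ on $\cH$ and $\cU_t=R(\exp ta)$ on $\cK$. Integrating the estimate of Theorem~\ref{dilate} gives
\begin{equation}\label{LipV}
\Lip(V)\le C\|F\|_p\,.
\end{equation}
The argument now has two steps.

\medskip\noindent
{\bf First Step.} We construct an invariant projection. Let $P=VV^*$. Every $g\in G$ has the form $\exp(ta)$ with $|a|=1$ and $|t|\le\operatorname{diam}G$. So \eqref{rules} and \eqref{LipV}, with $p=\infty$, give
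$$\|R(g)PR(g)^{-1}-P\|\le C\|F\|\,.$$
Choose $\ep_0$ so that the right side is at most $1/10$. The average
$$\bar P:=\int_GR(g)PR(g)^{-1}dg$$
commutes with $R$, and satisfies $0\le\bar P\le1$ and $\|\bar P-P\|\le1/10$. Its spectrum is thus within $1/10$ of $\{0,1\}$, and $S:=2\bar P-1$ obeys $\|1-S^2\|\le9/25$. The spectral projection of $\bar P$ onto $[\frac12,1]$ is
$$\Pi=\tfrac12\big(1+S(S^2)^{-1/2}\big)\,.$$
It commutes with $R$, and $\|\Pi-P\|\le1/5$.

\medskip\noindent
{\bf Second Step.} We identify the range of $\Pi$ with $\cH$. Since $\|1-V^*\Pi V\|\le1/5$, the formula
$$W:=\Pi V\,(V^*\Pi V)^{-1/2}$$
defines an isometry $\cH\to\cK$. Its range is that of $\Pi P$. As $\Pi P\Pi\ge\frac45\Pi$, this is the whole range of $\Pi$, so $WW^*=\Pi$. Consequently
$$\tilde\rho(g):=W^*R(g)W$$
is a unitary representation of $G$ on $\cH$. Applying \eqref{rules} to the formulas for $\Pi$ and $W$ gives, for any choice of the groups $\cU_t$,
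\begin{equation}\label{LipW}
\Lip(W)\le C\big(\Lip(V)+\Lip(\bar P)\big)\,.
\end{equation}
For the present choice $\Lip(\bar P)=0$. Thus \eqref{LipV} yields
\begin{equation}\label{close}
\|\tilde\rho(\exp ta)-e^{tx(a)}\|_p\le\|R(\exp ta)W-We^{tx(a)}\|_p\le C|t|\,\|F\|_p\,.
\end{equation}
Taking $p=\infty$ shows that $\tilde\rho$ is norm-continuous, and hence smooth. Its differential $\rho:\g\to\fu(\cH)$ is a representation, and it does not depend on $a$ or $p$. Dividing \eqref{close} by $|t|$ and letting $t\to0$ gives $\|\rho(a)-x(a)\|_p\le C\|F\|_p$. This proves Theorem~\ref{main}.\hfill$\Box$

\begin{remark}
The correction is unique up to equivalence. If two representations $\rho,\rho'$ of $\g$ are sufficiently close, their exponentials satisfy $\sup_g\|\tilde\rho(g)-\tilde\rho'(g)\|<1$. Then $\int_G\tilde\rho'(g)\tilde\rho(g)^{-1}dg$ is an invertible intertwiner. An almost representation of small curvature therefore has well-defined multiplicities.\fin
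\end{remark}

\subsection{Approximately Conserved Observables}
An operator of large norm that almost commutes with $x$ need not almost commute with $\rho$. Nevertheless, it can be corrected along with $x$. We need this for Lie algebras with center.

\begin{proposition}\label{conserved}
In the setting of Theorem~\ref{main}, each bounded self-adjoint operator $B$ on $\cH$ determines a self-adjoint operator $B'$ commuting with $\rho$, in such a way that
$$\|B'-B\|\le C\beta(B)\,,\qquad\|[B_1',B_2']\|\le\|[B_1,B_2]\|+C\beta(B_1)\beta(B_2)\,.$$
\end{proposition}

\begin{proof}
Let $\tilde B$ be the fiberwise action of $B$ on $\cK$, and set $B':=W^*\tilde BW$. Both $\tilde B$ and $\Pi=WW^*$ commute with $R$, so $B'$ commutes with $\tilde\rho$.

Now take $p=\infty$, and let $\cU_t$ be $e^{itB}$ on $\cH$ and $e^{it\tilde B}$ on $\cK$. Lemma~\ref{frames}(iii) gives $\Lip(V)\le C\beta(B)$. Since $\cU_t$ commutes with $R$, we also have $\Lip(\bar P)\le\Lip(P)\le2\Lip(V)$. By \eqref{LipW},
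$$\|\tilde BW-WB\|\le C\beta(B)\,.$$
Multiplying by $W^*$ gives the first estimate. Multiplying by $1-\Pi$ gives $\|(1-\Pi)\tilde BW\|\le C\beta(B)$. The second estimate then follows from
$$B_1'B_2'=W^*\tilde B_1\tilde B_2W-W^*\tilde B_1(1-\Pi)\tilde B_2W\,.\qedhere$$
\end{proof}

\subsection{Casimir Constraints}
The linear bound in Theorem~\ref{main} is exactly what is needed to transfer the Casimir conditions from $x$ to $\rho$.

\begin{proof}[Proof of Corollary~\ref{conj}]
In both parts, the condition on $z_1$ gives $\|\sum_jx(e_j)^*x(e_j)\|\le Ck^2$, so $\|x\|\le Ck$. For large $k$, Theorem~\ref{main} provides a representation $\rho$ with $\|x-\rho\|\le C/k$. Replacing one factor at a time in each monomial of $z_i$, we find
$$\|x(z_i)-\rho(z_i)\|\le Ck^{d_i-2}\,.$$
If $V_\mu$ occurs in $\rho$, then $p_i(\mu+\delta)$ is an eigenvalue of $\rho(z_i)$. The case $i=1$ proves (a).

Under the hypotheses of (b), homogeneity gives
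$$p_i\Big(\frac{\mu+\delta}k\Big)-p_i\Big(\lambda+\frac\nu k\Big)=O(k^{-2})\,,\qquad 1\le i\le l\,.$$
On the closed Weyl chamber the map $(p_1,\ldots,p_l)$ is injective and proper. It is a local diffeomorphism at the regular point $\lambda$, because its Jacobian is a nonzero multiple of the product of the positive roots \cite[Chapter 3]{Hum}. Hence $(\mu+\delta)/k$ tends to $\lambda$, and then
$$|\mu+\delta-k\lambda-\nu|\le C/k\,.$$
Here $\mu+\delta-k\lambda$ lies in the weight lattice and $\nu$ is fixed. For large $k$, this forces $\nu$ to be integral and $\mu=k\lambda+\nu-\delta$.
\end{proof}

\begin{remark}\label{four}
In higher rank, the quadratic Casimir alone need not impose any integrality condition. For $\su(2)^{\oplus4}$, the values of $|\mu+\delta|^2$ are $\frac14(n_1^2+\cdots+n_4^2)$ with positive integers $n_i$. By the four-square theorem, every $\kappa\ge0$ is within a bounded distance of such a value.\fin
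\end{remark}

\section{Stability of General Lie Algebras}\label{sec:general}

This section proves Theorem~\ref{classify}. We first pass to the quotient $\g/\fn$, then settle the case in which it is reductive, and finally reduce the remaining cases to two explicit models.

\subsection{Contracting Directions}
We say that a Lie algebra has {\it imaginary spectrum} if all eigenvalues of all the operators $\ad a$ are purely imaginary.

\begin{lemma}\label{contract}
The subspace $\fn$ is an ideal, and $\fq:=\g/\fn$ has imaginary spectrum. Every almost representation of $\g$ satisfies $\|x(b)\|\le C|b|\,\|F_x\|$ for $b\in\fn$.
\end{lemma}

\begin{proof}
The subspace $\fn$ is preserved by all automorphisms of $\g$, so it is an ideal. Applying its definition to $a$ and to $-a$ shows that it contains the real invariant subspaces of $\ad a$ belonging to eigenvalues with nonzero real part. Hence $\fq$ has imaginary spectrum.

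Suppose that $b(t)=e^{t\ad a}b$ tends to zero. It then does so exponentially, and
$$\frac d{dt}\Big(e^{-tx(a)}x(b(t))e^{tx(a)}\Big)=-e^{-tx(a)}F_x(a,b(t))\,e^{tx(a)}\,.$$
Thus $\|x(b)\|\le\|F_x\|\,|a|\int_0^\infty|b(t)|\,dt$. It remains to choose a basis of $\fn$ consisting of such vectors.
\end{proof}

In particular, every representation of $\g$ factors through the projection $\pi:\g\to\fq$. Let $\iota$ be a linear section of $\pi$. By the lemma, $x\circ\iota$ has curvature at most $C\|F_x\|$, and $\|x-x\circ\iota\circ\pi\|\le C\|F_x\|$. Conversely, almost representations of $\fq$ pull back to $\g$. Therefore
$$\omega_\g(\ep)\le C\ep+C\omega_\fq(C\ep)\,,\qquad\omega_\fq(\ep)\le C\omega_\g(C\ep)\,,$$
and it suffices to prove Theorem~\ref{classify} for $\fq$.

\subsection{The Reductive Case}\label{ssec:reductive}
Suppose that $\fq$ is reductive. A noncompact semisimple Lie algebra contains an element whose adjoint action has a nonzero real eigenvalue. So $\fq=\fk\oplus\R^m$, with $\fk$ compact semisimple or zero. We use two published results.
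\begin{itemize}
\item There is a universal $C$ such that any two Hermitian matrices $B_1,B_2$ lie within $C\|[B_1,B_2]\|^{1/2}$ of a commuting Hermitian pair \cite{KS}.
\item There are $c>0$ and triples of Hermitian matrices, with commutators tending to zero in norm, at distance at least $c$ from all commuting Hermitian triples \cite{Dav}.
\end{itemize}

Let $\|F_x\|\le\ep$ be small, and let $iB_1,\ldots,iB_m$ be the images of a basis of $\R^m$. Apply Theorem~\ref{main} and Proposition~\ref{conserved} to $x|_\fk$; if $\fk=0$, take $B_j'=B_j$. We obtain a representation $\rho$ of $\fk$ and operators $B_j'$ commuting with it. All of these are within $C\ep$ of the original operators, and $\|[B_i',B_j']\|\le C\ep$. For $m\le1$ this proves (i).

For $m=2$, the commutant of $\rho$ is a direct sum of matrix algebras. Applying \cite{KS} in each summand gives $\omega_\fq(\ep)\le C\ep^{1/2}$. For the reverse inequality, let $x$ vanish on $\fk$ and let $B_1,B_2$ be $t$ times two different Pauli matrices. The curvature has order $t^2$, while the distance to commuting pairs is a positive multiple of $t$. This proves (ii).

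For $m\ge3$, use the triples of \cite{Dav} on three of the central generators, and zero on the rest of $\fq$. Rescaling them so that the curvature equals $\ep$ makes their distance to representations tend to infinity. Hence $\omega_\fq(\ep)=\infty$.

\subsection{Two Unstable Models}
The next two examples truncate an infinite-dimensional representation by means of a slowly varying cutoff. In both, $t\ge1$, and $L\ge2$ is an integer.

\begin{example}\label{motion}
Let a Lie algebra $\mathfrak l$ act by skew-symmetric maps on a Euclidean space $E$ of dimension at least two, and consider $E\rtimes\mathfrak l$. On the $L^2$-space of the unit sphere of $E$, let $N$ be the degree of spherical harmonics. For $v\in E$, let $M_v$ be multiplication by $\langle v,\cdot\rangle$. Put $f=\max(1-N/L,0)$ and
$$x(v):=it\,fM_vf\,,$$
and let $\mathfrak l$ act by infinitesimal rotations. These operators preserve the finite-dimensional space $\{N\le L\}$, to which we restrict them.

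Rotations commute with $N$, so the relations that involve $\mathfrak l$ hold exactly. The operator $M_v$ changes the degree by $\pm1$, whence $\|[f^2,M_v]\|\le4|v|/L$. Since
$$[fM_vf,fM_wf]=f\big([M_v,f^2]M_w-[M_w,f^2]M_v\big)f\,,$$
we get $\|F_x\|\le Ct^2/L$. Applying $x(v)$ to the constant function shows that
$$\|x(v)\|\ge\frac{t\,|v|}{2\sqrt{\dim E}}\,.$$\fin
\end{example}

\begin{example}\label{heis}
Consider the Heisenberg algebra, with basis $P_j,Q_j,Z$ and nonzero brackets $[P_j,Q_j]=Z$, $1\le j\le n$. Let $c_j$ be the annihilation operators on the Fock space of $n$ oscillators, and $N$ the number operator. As in the Holstein--Primakoff construction \cite{HP,CHW}, we dress the $c_j$ with a square root that eventually vanishes:
$$b_j:=\varphi(N)^{1/2}c_j\,,\qquad\varphi(s):=\max\Big(1-\frac{\log(1+s)}L,\,0\Big)\,.$$
Let $s_0$ be the first integer at which $\varphi$ vanishes. The $b_j$ and $b_j^*$ preserve the finite-dimensional space $\{N\le s_0\}$, to which we restrict them. Setting $\varphi(-1):=1$, we compute
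\begin{gather*}
[b_i,b_j]=0\,,\qquad[\varphi(N),b_j]=\big(\varphi(N)-\varphi(N+1)\big)b_j\,,\\
[b_i,b_j^*]=\delta_{ij}\varphi(N)+\big(\varphi(N)-\varphi(N-1)\big)c_j^*c_i\,.
\end{gather*}
For $s\ge1$ we have $|\varphi(s)-\varphi(s-1)|\le1/(sL)$. On the level $N=s$, the operators $c_j$ and $c_j^*c_i$ have norm at most $\sqrt s$ and $s$, respectively. Hence
$$x(P_j):=\frac{it(b_j+b_j^*)}{\sqrt2}\,,\qquad x(Q_j):=\frac{t(b_j-b_j^*)}{\sqrt2}\,,\qquad x(Z):=-it^2\varphi(N)$$
defines an almost representation with $\|F_x\|\le Ct^3/L$ and $\|x(Z)\|=t^2$.\fin
\end{example}

\subsection{Proof of Theorem \ref{classify}}
By Subsection~\ref{ssec:reductive}, we may assume that $\fq$ is not reductive, that is, $\fs:=[\fq,\rad\fq]\ne0$. Every finite-dimensional representation of $\fq$ vanishes on $\fs$, because its image is a subalgebra of $\fu(\cH)$ and is therefore reductive. It suffices to find almost representations with arbitrarily small curvature that are arbitrarily large on $\fs$.

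Let $\fq'$ be the quotient of $\fq$ by an ideal that is maximal among those not containing $\fs$. The image of $\fs$ is $\fs'=[\fq',\rad\fq']$. It is nonzero and lies in every nonzero ideal of $\fq'$. Being a minimal ideal and solvable, $\fs'$ is abelian, and it is an irreducible module over $\mathfrak l:=\fq'/\fs'$. The algebra $\mathfrak l$ is reductive with imaginary spectrum, hence compact. There are two cases.

Suppose first that $\mathfrak l$ acts nontrivially on $\fs'$. By Schur's lemma, its center acts by semisimple operators, and these have imaginary eigenvalues. Thus $\mathfrak l$ generates a relatively compact group of linear maps, and it preserves an inner product on $\fs'$. In particular $\dim\fs'\ge2$. The cohomology of a reductive Lie algebra with values in a nontrivial irreducible module vanishes \cite{HS}, so $H^2(\mathfrak l,\fs')=0$. Hence $\fq'\cong\fs'\rtimes\mathfrak l$, as in Example~\ref{motion}.

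Suppose instead that the action is trivial, so that $\fs'$ is a central line. A Levi subalgebra of $\fq'$ then acts on $\rad\fq'$ both nilpotently and completely reducibly, hence trivially. It is therefore an ideal not containing $\fs'$, and must be zero. So $\fq'$ is solvable and $[\fq',\fq']=\fs'$. Every central line is an ideal, so the center of $\fq'$ is exactly $\fs'$. Thus $\fq'$ is a Heisenberg algebra, as in Example~\ref{heis}.

In either case, take $t$ large and then $L$ larger still, and pull the example back to $\fq$. This shows that $\omega_\fq(\ep)=\infty$ for every $\ep>0$, and completes the proof.\hfill$\Box$

\section{An Almost Representation of $\su(3)$}\label{sec:su3}

We close by showing that bounded curvature, as opposed to small curvature, does not keep an almost representation near a representation.

\begin{proposition}\label{su3}
There are finite-dimensional almost representations $x_k$ of $\su(3)$ such that $\sup_k\|F_{x_k}\|<\infty$ and $\inf_\rho\|x_k-\rho\|\to\infty$.
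\end{proposition}

Geometrically, $x_k$ quantizes a rank two bundle over $\mathbb{CP}^2$ that is not homogeneous, namely the kernel of a surjection $\mathcal O^{\oplus3}\to\mathcal O(2)$. The proof uses only oscillators and a dimension count.

\medskip\noindent
{\bf First Step.} We construct $x_k$. Give $\su(3)$ the inner product $-\tr(ab)$. Let $c_1,c_2,c_3$ be annihilation operators, $N_j=c_j^*c_j$, and let $\cF_k$ be level $k\ge2$ of their Fock space. It has dimension $\frac12(k+1)(k+2)$, and carries the representation $\tau(a)=\sum_{i,j}a_{ij}c_i^*c_j$. We also write $\tau$ for the diagonal action on $\cF_k^{\oplus3}$. Define
$$M:\cF_k^{\oplus3}\to\cF_{k+2}\,,\qquad M(\psi_1,\psi_2,\psi_3)=\sum_j(c_j^*)^2\psi_j\,.$$
On $\cF_{k+2}$ we have $MM^*=\sum_jN_j(N_j-1)$, and so
$$k^2/3\le MM^*\le(k+2)^2\,.$$
In particular $M$ is onto, and $\cH_k:=\ker M$ has dimension
\begin{equation}\label{dim}
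\dim\cH_k=\tfrac32(k+1)(k+2)-\tfrac12(k+3)(k+4)=k^2+k-3\,.
\end{equation}

The entries of $\tau(a)M-M\tau(a)$ are $2\sum_ia_{ij}c_i^*c_j^*$, of norm at most $Ck|a|$. By the Leibniz rule, the projection $\Pi_k=1-M^*(MM^*)^{-1}M$ onto $\cH_k$ satisfies
$$\|[\tau(a),\Pi_k]\|\le C|a|\,.$$
Let $x_k(a)$ be the compression of $\tau(a)$ to $\cH_k$. Its curvature is
$$F_{x_k}(a,b)=\Pi_k\tau(b)(1-\Pi_k)\tau(a)\Pi_k-\Pi_k\tau(a)(1-\Pi_k)\tau(b)\Pi_k\,,$$
which is bounded uniformly in $k$.

\medskip\noindent
{\bf Second Step.} Suppose that, for infinitely many $k$, there is a representation $\rho_k$ on $\cH_k$ with $\|\rho_k-x_k\|\le C$. We locate its highest weights $\mu=(\mu_1\ge\mu_2\ge\mu_3)$, normalized by $\sum_j\mu_j=0$.

The operator $-\sum_je_j^2$ acts on $V_\mu$ by $|\mu|^2+2(\mu_1-\mu_3)$, and on $\cF_k$ by $\frac23k^2+2k$. The commutator bound above gives $-\sum_jx_k(e_j)^2=\frac23k^2+O(k)$. Since $\|x_k\|=O(k)$, the same holds for $\rho_k$. Hence
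$$|\mu|^2=\tfrac23k^2+O(k)\,.$$
Extend all maps complex-linearly, and let $h=\operatorname{diag}(-\frac13,-\frac13,\frac23)$. Then $\tau(h)=N_3-k/3$, so $x_k(h)\ge-k/3$. It follows that $\mu_3\ge-k/3-C_0$ for a constant $C_0$. The numbers $n_j=\mu_j+k/3+C_0$ are thus nonnegative, and
$$\sum_jn_j=k+3C_0\,,\qquad n_1\sum_jn_j\ge\sum_jn_j^2=k^2+O(k)\,.$$
Therefore $n_1=k+O(1)$, while $n_2$ and $n_3$ are bounded. In other words,
$$(\mu_1-\mu_2,\ \mu_2-\mu_3)=(k+s,\ t)$$
for bounded integers $s$ and $t\ge0$. Weyl's formula reads
$$\dim V_\mu=\tfrac12(t+1)(k+s+1)(k+s+t+2)\,.$$

By \eqref{dim}, the number of irreducible summands of $\rho_k$ is bounded. Along a subsequence, the list of pairs $(s,t)$ is therefore constant. The dimensions of the summands then add up to $k^2+k-3$ as polynomials in $k$. Comparing leading coefficients gives $\sum(t+1)=2$, which leaves two possibilities.
\begin{itemize}
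\item There is one summand, with $t=1$. The coefficient of $k$ is then $2s+4$, which cannot equal $1$.
\item There are two summands, with $t=0$. The constant term is then a sum of two numbers of the form $\frac12(s+1)(s+2)\ge0$, which cannot equal $-3$.
\end{itemize}
This contradiction proves Proposition~\ref{su3}.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{IKP} L.~Ioos, D.~Kazhdan and L.~Polterovich, {\it Almost representations of algebras and quantization}, arXiv:2005.11693. Statement numbers refer to the arXiv version.

\bibitem{CHW} R.~Casals, G.~Herczeg and A.~Waldron, {\it Dynamical quantization of contact structures}, arXiv preprint, March 2021.

\bibitem{BF} I.~A.~Batalin and E.~S.~Fradkin, {\it Operatorial quantization of dynamical systems subject to second class constraints}, Nucl. Phys. B {\bf 279} (1987).

\bibitem{GKR} K.~Grove, H.~Karcher and E.~A.~Ruh, {\it Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. {\bf 211} (1974).

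\bibitem{Kaz} D.~Kazhdan, {\it On $\varepsilon$-representations}, Israel J. Math. {\bf 43} (1982).

\bibitem{BMS} M.~Brannan, J.~Matsuda and E.~S\'eguin, {\it Representation stability for compact and discrete quantum groups}, arXiv:2608.26362.

\bibitem{GH} W.~T.~Gowers and O.~Hatami, {\it Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. {\bf 208} (2017).

\bibitem{DOT} M.~De Chiffre, N.~Ozawa and A.~Thom, {\it Operator algebraic approach to inverse and stability theorems for amenable groups}, Mathematika {\bf 65} (2019).

\bibitem{Gro} M.~Gromov, {\it Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, in Functional Analysis on the Eve of the 21st Century, Vol.~II, Birkh\"auser, 1996.

\bibitem{Lin} H.~Lin, {\it Almost commuting selfadjoint matrices and applications}, in Operator Algebras and Their Applications, Fields Inst. Commun. {\bf 13} (1997).

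\bibitem{KS} I.~Kachkovskiy and Y.~Safarov, {\it Distance to normal elements in $C^*$-algebras of real rank zero}, J. Amer. Math. Soc. {\bf 29} (2016).

\bibitem{Dav} K.~R.~Davidson, {\it Almost commuting Hermitian matrices}, Math. Scand. {\bf 56} (1985).

\bibitem{Osin} D.~V.~Osin, {\it Exponential radicals of solvable Lie groups}, J. Algebra {\bf 248} (2002).

\bibitem{Hum} J.~E.~Humphreys, {\it Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.

\bibitem{HP} T.~Holstein and H.~Primakoff, {\it Field dependence of the intrinsic domain magnetization of a ferromagnet}, Phys. Rev. {\bf 58} (1940).

\bibitem{HS} G.~Hochschild and J.-P.~Serre, {\it Cohomology of Lie algebras}, Ann. of Math. {\bf 57} (1953).

\end{thebibliography}

\end{document}
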